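\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\E}{\mathbb E}\newcommand{\uH}{\mathbb H}
\newcommand{\G}{\Gamma}\newcommand{\om}{\omega}\newcommand{\g}{\gamma}
\newcommand{\eps}{\varepsilon}\newcommand{\vk}{\varkappa}\newcommand{\la}{\lessapprox}

\begin{document}
\title[Beyond the mean value bound]{Lattice points and distances in dimension three beyond the mean value bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A spectral identity, positivity and a mean value bound for periods give the error term $e^{3R/2}$ in the lattice point problem in hyperbolic three-space. We lower this exponent by an absolute constant, for every lattice and every pair of centres. The same argument takes Falconer's estimate for a single distance in a separated subset of $\R^3$ past its Fourier-analytic threshold. Our main tool is an incidence theorem for points and curved surfaces.
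\end{abstract}
\maketitle

\section{Introduction}

There is a standard way to get quantitative information about a lattice with no arithmetic structure. One takes a spectral identity with a positive geometric side and inserts a test function concentrated on a short interval. The spectral side is then estimated by the Cauchy--Schwarz inequality and a mean value bound for periods. Reznikov \cite{Re}, following Good \cite{Go}, obtained in this way the exponent $1/3$ for Fourier coefficients of Maass forms, and traced such identities to Gelfand pairs.

This scheme uses no cancellation between different automorphic representations. We prove that such cancellation occurs, for all lattices, in the identity attached to two periods of the Gelfand pair $(PSL_2(\mathbb C),PSU(2))$.

\subsection{Lattice points in hyperbolic space}
Let $\G\subset PSL_2(\mathbb C)$ be a lattice, cocompact or not, and let $z,w\in\uH^3$. Let $u_j$ be an orthonormal system of the Laplace eigenfunctions on $\G\backslash\uH^3$ with eigenvalues $s_j(2-s_j)$, $1<s_j\le2$. Put
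$$N(R)=\#\{\g\in\G: d(z,\g w)\le R\},\qquad M(R)=\sum_j\frac{\pi\,u_j(z)\overline{u_j(w)}}{s_j(s_j-1)}\,e^{s_jR}.$$
The scheme above gives $N(R)=M(R)+O(e^{3R/2})$, with the exponent of Lax and Phillips \cite{LP}.

\begin{theorem}\label{A}
There is an absolute constant $\delta>0$ such that, for every lattice $\G$ and all $z,w\in\uH^3$,
$$N(R)=M(R)+O_{\G,z,w}\big(e^{(3/2-\delta)R}\big).$$
\end{theorem}

\subsection{Distances in Euclidean space}
The Euclidean form of the scheme is due to Falconer \cite{Fa}. For a $1$-separated set of diameter $O(R)$ in $\R^3$, it gives an upper bound of the correct order for the number of distances in an interval of length $R^{-1/2}$ around $R$. Shorter intervals can also be treated.

\begin{theorem}\label{B}
There is an absolute constant $\delta>0$ such that every $1$-separated subset $\mathcal A$ of a ball of radius $R\geq1$ in $\R^3$ satisfies
$$\#\big\{(a,a')\in\mathcal A^2:\ \big||a-a'|-R\big|\le R^{-1/2-\delta}\big\}\ll R^{9/2-\delta}.$$
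\end{theorem}

\subsection{The incidence theorem}
For a random finite set $Z\subset\R^3$ write $Z(U)=\#(Z\cap U)$. We call $Z$ {\it $\nu$-uniform} if, for a fixed $C$ and all Borel sets $U,U'$,
\begin{equation}\label{unif}
\begin{gathered}
\E Z(U)\le C\nu|U|,\qquad \E\big(Z(U)-C\nu|U|\big)_+^2\le C\nu|U|,\\
\E\#\{(p,p')\in(Z\cap U)\times(Z\cap U'):p\ne p'\}\le C\nu^2|U||U'|.
\end{gathered}
\end{equation}

\begin{theorem}\label{C}
Let $\eps=10^{-4}$. There is an integer $J$ with the following property. Let $h$ be a power of $2^8$, $D=h^J$, $\nu=h^{4+\eps}$ and $h^{-2\eps}\le\nu'\le1$. Let $P\subset[0,1]^2\times[0,D]$ be $\nu$-uniform and let $L\subset[0,D]^3$ be $\nu'$-uniform, with arbitrary dependence between them. For $p=(\xi,b,s)$ and $q=(x,y,\sigma)$ put
$$\Delta(p,q)=s+bx+\xi^2x^2/D-\xi y-\sigma .$$
Then for every real $\phi\in C_c^\infty(\R)$ with $\int\phi=0$,
$$\E\sum_{q\in L}\Big|\sum_{p\in P}\phi(h\Delta(p,q))\Big|\ll h^{-\eps/2}\cdot\nu\nu'D^3/h .$$
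\end{theorem}

Here $\nu\nu'D^3/h$ is the number of incidences for independent sets. The $L^2$ method gives cancellation only when $\nu\nu'$ exceeds $h^4$, and the theorem reaches below this threshold.

The idea of the proof is as follows. A bias would force the energy of the inner sum to concentrate near $L$. After local averaging, this energy is a diagonal term plus a sum over the curves in which nearly parallel surfaces $\Delta(p,\cdot)=0$ meet. That sum is small unless many of the curves cross each other, in which case they form clusters through a point or on a surface. Nearly parallel members of a cluster cross again, and on a longer scale their crossing has a better relative precision. Only logarithms are lost in this step, so it can be repeated until the precision resolves the term $\xi^2x^2/D$. The clusters are then so rigid that a direct count shows them to be rare.

\subsection{Remarks}
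\subsubsection{Scope}
The constant $\delta$ is effective but very small. The argument needs surfaces that meet in curves. It therefore says nothing about Selberg's exponent $2/3$ in the hyperbolic plane, or about the Fourier coefficients of \cite{Re}.

\subsubsection{Historical remarks}
For the classical lattice point theorem see \cite{LP}, \cite{Le}, \cite{EGM}. For almost all centres much better error terms have recently been obtained \cite{CD}. We know of no earlier improvement of the exponent for a general lattice and given centres. For {\it exact} unit distances among $n$ points of $\R^3$, the corresponding bound $n^{3/2}$ was improved by Zahl \cite{Za}. For approximate distances, Falconer's threshold is sharp for certain curved norms \cite{IS}.

Several ideas below come from elsewhere. Lemma \ref{avg} is a discrete velocity averaging lemma \cite{GLPS}. Lemma \ref{scale} adapts the high--low method and the thickening argument of Guth, Solomon and Wang \cite{GSW}. The alternative between points and surfaces is modelled on Guth and Katz \cite{GK}, and the final count is in the spirit of Elekes and Szab\'o \cite{ES}.

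In Section \ref{spheres} we deduce Theorems \ref{A} and \ref{B} from Theorem \ref{C}. Section \ref{chords} reduces Theorem \ref{C} to a bound for sums over curves, which is proved in Section \ref{neigh}. The appendix describes the clusters.

\section{Distances in two windows}\label{spheres}

We treat both spaces together, with $R$ large. In $\uH^3$ put $V=e^R$ and $\tau(r)=r-R$, and let $r$ run over the distances $d(z,\g w)$. In $\R^3$ put $V=R^3$ and $\tau(r)=r/R-1$, and let $r$ run over the distances $|a-a'|$. In both cases set
$$S_\phi(K)=\sum_r\phi(K\tau(r)),\qquad V^{1/3}\le K\le V .$$

\subsection{The classical bounds}
Let $\vartheta$ be smooth and nondecreasing, with $\vartheta=0$ on $(-\infty,-1]$ and $\vartheta(t)+\vartheta(-t)=1$. In $\uH^3$ let $N_K(R)=\sum_r\vartheta(K(R-r))$. At a tempered parameter $t$, the spherical transform of this kernel is
$$4\pi\int_0^\infty\vartheta(K(R-r))\frac{\sin tr}{t}\sinh r\,dr\ll e^R\min(R,t^{-2})(1+|t|/K)^{-10}.$$
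By Bessel's inequality, the spectrum with $|t|\le T$, Eisenstein series included, has square mass $O_z(T^3)$ at $z$ for $T\ge1$. The spectral expansion \cite{EGM} therefore gives
\begin{equation}\label{class}
N_K(R)=M(R)+O(VK+V^2/K^2).
\end{equation}
In particular $N(R)=M(R)+O(V^{3/2})$. In both spaces we have, for $\phi\in C_c^\infty$,
\begin{equation}\label{upper}
S_\phi(K)\ll V^2/K+VK .
\end{equation}
In $\uH^3$ this follows from \eqref{class}. In $\R^3$, the Fourier transform of the shell $\phi(K\tau(|x|))$ is $O(R^2K^{-1}|\zeta|^{-1}(1+R|\zeta|/K)^{-10})$, and $|\sum_ae^{ia\cdot\zeta}|^2$ has integral $O(V)$ over every unit ball. So the frequencies $|\zeta|\gg1$ contribute $O(VK)$. The other frequencies see the shell smoothed to unit width, and contribute $O(V^2/K)$.

\subsection{Proof of Theorems \ref{A} and \ref{B}}
\begin{proposition}\label{gain}
There is an absolute $\delta_0>0$ such that $S_\phi(K)\ll V^{2-4\delta_0}/K$ whenever $\int\phi=0$ and $V^{1/2-\delta_0}\le K\le V^{1/2+\delta_0}$.
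\end{proposition}

Take $K_0\asymp V^{1/2-\delta_0/2}$ and $K_1=2^iK_0\asymp V^{1/2+\delta_0/2}$. We have $N_{2K}-N_K=S_\phi(K)$ for the odd function $\phi(t)=\vartheta(-2t)-\vartheta(-t)$. Summing over dyadic $K$ and using \eqref{class} at $K_0$, we get $N_{K_1}=M+O(V^{3/2-\delta_0/2})$. Since $N(R)$ lies between the two numbers $N_{K_1}(R\pm1/K_1)$, Theorem \ref{A} follows.

For Theorem \ref{B}, take a bump $\varphi\ge1_{[-1,1]}$ and $\phi(t)=2\varphi(2t)-\varphi(t)$. The same telescoping and \eqref{upper} give $K_1S_\varphi(K_1)\ll V^2$. \qed

The rest of this section proves the proposition. Let $\theta>0$ be a sufficiently small absolute constant, $h\asymp V^\theta$, $D=h^J$ and $\delta_0=\theta\eps/8$.

\subsection{The windows}
Put $\nu=h^{4+\eps}$ and define $\alpha,\lambda,\nu'$ by
$$4K\alpha^4=hD,\qquad V\lambda^2\alpha^8=\nu D,\qquad V\lambda^{-2}\alpha^8=\nu'D^3 .$$
Then $\alpha=V^{-1/8}D^{O(1)}$ and $\lambda=D^{O(1)}$. Moreover $\nu'\asymp h^{-\eps}V^2/K^4$ lies in $[h^{-2\eps},1]$. We parametrize two windows $W_1\ni p$ and $W_2\ni q$ by $(\xi,b,s)$ and $(x,y,\sigma)$ in $[0,1]^3$.

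In the upper half-space take $p=(\zeta_1,e^{-t_1})$ and $q=\iota(\zeta_2,e^{-t_2})$, where $\iota$ extends $\zeta\mapsto-1/\zeta$ and
$$\zeta_1=\lambda(\alpha\xi+i\alpha^3b),\quad \zeta_2=-\tfrac2\lambda(\alpha^3y+i\alpha x),\quad t_1=\tfrac R2+4\alpha^4s,\quad t_2=\tfrac R2-4\alpha^4\sigma .$$
Then $2\cosh d(p,q)=e^{t_1+t_2}\big(|1+\zeta_1\zeta_2|^2+O(V^{-1})\big)$.

In $\R^3$ take $p=R(e_3-v_1)$ and $q=Rv_2$. Here $v_1,v_2$ are near $e_3$, with horizontal parts $\lambda(\alpha\xi,\alpha^3b)$ and $\frac4\lambda(-\alpha^3y,\alpha x)$, and lengths $1+4\alpha^4s$ and $1-4\alpha^4\sigma$. Then
$$|p-q|^2/R^2=|v_1|^2+|v_2|^2-1+2(v_1-e_3)\cdot(v_2-e_3).$$

In both cases Taylor's formula gives
\begin{equation}\label{taylor}
\tau(d(p,q))=4\alpha^4\big(s+bx+\xi^2x^2-\xi y-\sigma+O(V^{-1/5})\big).
\end{equation}
Up to factors $1+O(V^{-1/5})$, the $\sigma$-derivative of this quantity is $-4\alpha^4$ and the volume elements are constant. The volumes of the windows are $\asymp\nu D$ and $\asymp\nu'D^3$. After multiplying $s,x,y,\sigma$ by $D$, we have $K\tau=h\Delta$ up to a negligible error.

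In $\uH^3$, move the sets $\G z$ and $\G w$ by $u^{-1}$, with $u$ uniformly distributed in $\G\backslash PSL_2(\mathbb C)$. In $\R^3$, extend $\mathcal A$ with period $10R$, move it by a uniformly random motion, and use it for both windows. Cut each parameter cube into cells of side $D^{-10}$. Move each point that falls in a window, independently, to a uniformly random position in its cell. This defines $P$ and $L$.

\subsection{Uniformity}
We verify \eqref{unif} for $P$. For $L$, use $x$ in place of $\xi$. The first moment bound is clear.

Two jointly invariant random measures have a radial {\it correlation measure} $\mathfrak m$. It is defined by $\E\iint F\,d\mu_1d\mu_2=\iint F(p,\cdot)\,d\mathfrak m_p\,dp$, where $\mathfrak m_p$ is $\mathfrak m$ centred at $p$. Let $v(r)$ be the volume of the ball $B_r$, and let $\mu$ be the counting measure of the moved set.

Write $\mu=\varrho+\mu'$ with $\varrho=k*\mu$, where $k$ is bounded, radial and supported in $B_1$. In $\R^3$ choose $k$ with $\int k=1$. In $\uH^3$ choose its spherical transform to be $1$ at every $s_j$. By separation, $\varrho$ is a bounded function. The correlations of $\mu'$ with $\mu$ and with $\varrho$ satisfy
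\begin{equation}\label{disc}
\mathfrak m(B_r)\ll v(r)^{3/4}\qquad(r\ge5).
\end{equation}
In $\R^3$ this holds because $\mu'(B_r)\ll r^2$. In $\uH^3$, the classical estimate with $w=z$ shows that the autocorrelation of $\mu$ is a combination of the spherical functions with parameters $s_j$, plus a measure satisfying \eqref{disc}. Passing from $\mu$ to $\mu'$ kills the first part. Convolution with $k$ preserves \eqref{disc}, since $k*1_{B_r}$ has bounded radial variation.

We claim that, for any two cells $c,c'$,
\begin{equation}\label{cells}
\E\,\mu'(c)\mu(c'),\quad \E\,\mu'(c)\varrho(c')\ \ll\ V^{-1/30},
\end{equation}
where the pairing of a point with itself is omitted.

Consider first pairs with $|\xi-\xi'|\le V^{-1/10}$. Let $\mathsf a$ be the area of the $(b,s)$-section of $W_1$. A sphere of radius $r\gg1$ centred in $W_1$ meets $W_1$ in area $O(\mathsf a)$ in $\R^3$, and $O(\mathsf ae^{r/2})$ in $\uH^3$. A ball of this radius contains $O(v(r))$ points. Summing over dyadic values of $v(r)$, and using that $\varrho$ is bounded, we find that these pairs contribute $O(D^{O(1)}V^{-1/10})$.

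For the other pairs, fix $p',b,s$ and a dyadic range of $|\xi-\xi'|$. There $v=v(d(p,p'))\ge V^{1/4}$, and $dv/d\xi$ is piecewise monotone with $|dv/d\xi|\gg v$. The integral over $\xi$ equals $\int|dv/d\xi|^{-1}d\mathfrak m$, which is $O(v^{-1/4})$ by \eqref{disc} and partial integration. This proves \eqref{cells}.

The pair bound in \eqref{unif} follows from \eqref{cells} and the boundedness of $\varrho$. For the remaining bound, let $F$ equal, on each cell, the proportion of that cell lying in $U$. Then $\varrho(F)\ll\nu|U|$ for every outcome. Also $\E\mu'(F)^2\ll\nu|U|$ by \eqref{cells}, and $\E(P(U)-\mu(F))^2\le\E\mu(F)\ll\nu|U|$.

\subsection{Proof of Proposition \ref{gain}}
Consider the distribution of $\tau(d(p,q))$ under the volume measure of $W_1\times W_2$. Integrate first in $\sigma$ and use \eqref{taylor}. On $|\tau|\ll1/K$, the density is constant up to a factor $1+O(1/D)$, and it is $\asymp\nu\nu'D^4\alpha^{-4}$.

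The correlation measure of the two moved sets is a multiple of the counting measure of the distances $r$. The multiple is $\asymp v(R)/V^2$ in both spaces. Hence, by \eqref{upper},
$$S_\phi(K)\ll\frac{\alpha^4V^2}{\nu\nu'D^4}\,\Big|\E\sum_{p\in P,\ q\in L}\phi(h\Delta(p,q))\Big|+\frac{V^2/K+VK}{D}.$$
The last term also absorbs the displacement of the points within their cells. Theorem \ref{C} bounds the right side by $O(h^{-\eps/2}V^2/K)$. \qed

\section{Chords}\label{chords}

\subsection{A bound for sums over chords}\label{setup}
Here and in Section \ref{neigh} we allow
$$h^2\le\nu\le h^5,\qquad h^{-4}\le\kappa D\le4,\qquad H=\nu h^{-3/2},$$
and $P\subset[0,1]^2\times[0,D]$ is $\nu$-uniform. We call its points {\it particles} and put $f_p(x)=s+bx+\kappa\xi^2x^2$. For any fixed constant $C_0$, a {\it chord} is a pair of particles $\om=(p,p')$ with
$$C_0^{-1}\le h(\xi'-\xi)\le C_0,\qquad |b'-b|\le C_0/h,\qquad |s'-s|\le C_0D/h.$$
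The expected number of chords is $O(H^2D^2)$.

Define $\g_\om(x)\in\R^2$ by $\g_\om\cdot(\xi,1)=f_p$ and $\g_\om\cdot(\xi',1)=f_{p'}$. This is the curve in which the two surfaces meet. It is a quadratic polynomial with leading coefficient $\kappa C_\om$, where $C_\om=(\xi+\xi',-\xi\xi')$. On $[0,D]$ we have $\g_\om\ll D$ and $\g_\om'\ll1$.

\begin{proposition}\label{main}
Let $J$ be large. Let $\varphi_\om(t,z)$, which may depend on $P$, lie in a bounded subset of $C_c^\infty(\R\times\R^2)$ and have integral zero in $z$. Then on $[0,D]\times\R^2$ we can write $\sum_\om\varphi_\om(x/D,z-\g_\om(x))=G_1+G_2$, with
$$\E\|G_1\|_1\ll h^{-5/4}H^2D^3,\qquad \E\|G_2\|_2^2\ll h^{1/2-1/400}H^3D^3 .$$
\end{proposition}

\subsection{Proof of Theorem \ref{C}}
Cut the $(\xi,b)$-square into $h^2$ squares. Split $k=\sum_p\phi(h\Delta(p,\cdot))$ accordingly into pieces $k_i$. Fix a bump $\psi\ge1_{[-1,1]}$. The Cauchy--Schwarz and Sobolev inequalities give $k^2\ll h^2T$, where
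$$T=h\sum_i\int\psi(t)\big(k_i^2+h^{-2}(\partial_\sigma k_i)^2\big)(x,y,\sigma+t)\,dt
=\sum_{p,p'}\Psi\big(\Delta_p,\,h(\Delta_{p'}-\Delta_p)\big).$$
Here $\Delta_p=\Delta(p,\cdot)$, the particles $p,p'$ lie in the same square, and
$$\Psi(a,a')=\sum_{j=0,1}\int\psi(a-t/h)\,\phi^{(j)}(t)\,\phi^{(j)}(t+a')\,dt .$$
The function $\Psi$ is bounded in $C_c^\infty$ and has integral zero.

Let $T_1$ be the part of $T$ with $p\ne p'$. We claim that $T_1$ and its derivatives of order at most three have expected $L^1([0,D]^3)$-norm $O(h^{4-1/1000}D^3)$. The pairs with $|\xi-\xi'|\le h^{-3}$ contribute $O(\nu^2h^{-5}D^3)$, which is acceptable.

Sort the other pairs by the dyadic $u\in[h^{-2},2]$ with $u/4<h|\xi-\xi'|\le u/2$. Assign each pair to one of $O(1/u)$ intervals $[\xi_0,\xi_0+u]$ containing $\xi$ and $\xi'$. Substitute
$$\xi=\xi_0+u\tilde\xi,\qquad z=\big(u(y-2\xi_0x^2/D),\ \sigma+\xi_0y-\xi_0^2x^2/D\big).$$
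The pairs become chords of a $u\nu$-uniform set, with $\kappa=u^2/D$ and $H=u\nu h^{-3/2}$. Each term, and each derivative of it, has the form required in Proposition \ref{main}. The Jacobian of $(y,\sigma)\mapsto z$ is $u$. So the contribution of a given $u$ is
$$\ll u^{-2}\big(h^{-5/4}H^2+u^{1/2}h^{1/4-1/800}H^{3/2}\big)D^3=\big(h^{15/4+2\eps}+h^{4+3\eps/2-1/800}\big)D^3 .$$
This proves the claim.

On a unit cube $Q$, the diagonal part of $T$ is $O(P(U_Q))$ for a set $U_Q$ of bounded volume. By \eqref{unif}, the claim and Sobolev's inequality, $\sup_QT\ll\nu+e_Q$ with $\sum_Q\E e_Q\ll h^{4-1/1000}D^3$. Also $\sum_Q\E L(Q)^2\ll\nu'D^3$. Therefore
$$\E\sum_{q\in L}|k(q)|\ll h\nu^{1/2}\nu'D^3+h^{3-1/2000}\nu'^{1/2}D^3\ll h^{-\eps/2}\nu\nu'D^3/h.\qquad\qed$$

\section{Neighbouring chords}\label{neigh}

We assume that $h$ is large. We write $X\lesssim Y$ for $X\ll(\log h)^{O(1)}Y$, and $X\la Y$ for $|X|\ll\eta^{-C}Y$ with $C$ absolute. Here $\eta=h^{-c}$, and the absolute constant $c>0$ is so small that all the factors $\eta^{-C}$ that occur are at most $h^{1/100}$. Put
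$$\beta=\eta^{1/300},\qquad\rho_0=h^{-1/8},\qquad\rho_*=h^{20}.$$
We use freely the following consequence of Cauchy--Schwarz. For a finite set in a space of bounded dimension, the number of ordered pairs at distance $O(r)$, diagonal included, is bounded by a constant times the number of pairs in a common cube of side $r$.

\subsection{Frames}
For a dyadic interval $I\subset[0,D]$ with left endpoint $x_I$ and length $l$, put
$$w_l=(l/H)^{1/2},\qquad v_l=w_l/l,\qquad\vk_l=\kappa l^2/w_l,\qquad\|g\|_I=\sup\nolimits_I|g|/w_l .$$
A length is {\it admissible} if $l\ge H$ and $\vk_l\le h^{-1000}$. The {\it frame} of $I$ is obtained by rescaling $I$ to $[0,1]$ and dividing values by $w_l$. In it $\g_\om=A+Bx+\vk_lC_\om x^2$, and we write a difference of two such curves as $g=A_g+B_gx+\vk_lC_gx^2$. Averages are normalized by
$$\langle F\rangle_l=\frac{l}{H^2D^3}\,\E\sum_{|I|=l}\sum_\om F(\om,I),\qquad\text{so that}\quad\langle1\rangle_l\ll1 .$$

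For a third particle $q$ put $d_{\om,q}=f_q-\g_\om\cdot(\xi_q,1)$. Then $d_{\om,q}''=2\kappa(\xi_q-\xi)(\xi_q-\xi')$. Call $\om$ {\it isolated} on $I$ if no third particle has both $|\xi_q-\xi|\le h^{-0.95}$ and $\|d_{\om,q}\|_I\le h^{-0.95}$. Let $\Omega_I$ consist of the chords that are isolated on $I$ and on all its ancestors of admissible length. Thus $\Omega_I$ increases with $I$.

Consider the chords of $\Omega_I$ at bounded $\|\cdot\|_I$-distance from a given one. By isolation, no two of them share a particle, and their first particles are $1/h$-separated in a bounded region of $\R^3$. So
\begin{equation}\label{iso}
\text{these chords are pairwise disjoint, and there are }O(h^3)\text{ of them.}
\end{equation}
The average number of neighbours is
$$m(l,\rho)=\big\langle1_{\Omega_I}(\om)\,\#\{\om'\in\Omega_I\setminus\{\om\}:\|\g_\om-\g_{\om'}\|_I\le\rho\}\big\rangle_l .$$

A {\it $(\delta,\chi)$-graph} at scale $l$ is a choice, for every outcome and every $I$, of a graph on $\Omega_I$ whose edges satisfy, in the frame of $I$,
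\begin{equation}\label{edge}
\sup\nolimits_{[0,1]}|g|\le1,\qquad\min\nolimits_{[-1,2]}|g|\le\delta,\qquad|B_g\wedge C_g|\le\chi .
\end{equation}
Its size is $\langle\deg\rangle_l$. It is {\it spread} if, for each vertex and each $x\in[-1,2]$, at most $h^{0.3}$ edges at that vertex have $|g(x)|\le h^{-4}$. The last condition in \eqref{edge} is vacuous for $\chi=h$. Let $F(l,\delta)\le m(l,1)$ be the largest size of a $(\delta,h)$-graph, and let $F^*(l,\delta,\chi)$ be the largest size of a spread $(\delta,\chi)$-graph.

\subsection{Four lemmas}

\begin{lemma}\label{avg}
Let $\kappa l^2\le w$ and $Y\ge1$. Consider a set of chords whose velocities $\g'_\om(x_I)$ lie in a disc of radius $Yw/l$, and functions $\varphi_\om$ as in Proposition \ref{main}. Then
$$\Big\|\sum_\om\varphi_\om\Big(\frac{x-x_I}l,\frac{z-\g_\om(x)}w\Big)\Big\|_2^2\ll Ylw^2\,\#\{(\om,\om'):\sup\nolimits_I|\g_\om-\g_{\om'}|\le w\}.$$
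\end{lemma}

\begin{lemma}\label{three}
Let $l$ be admissible and $h^{-3}\le\jmath,\rho\ll1$. Attach to each chord an interval $\Xi_\om$ of length $\jmath$. Let $n(\om,I)$ count the third particles with $\xi_q\in\Xi_\om$ and $\|d_{\om,q}\|_I\le\rho$. Then $\langle\min(n,h^5)\rangle_l\ll h^{3/2}\jmath\rho^2$.
\end{lemma}

Together with \eqref{iso}, this gives
\begin{equation}\label{triv}
\langle1_{\om\notin\Omega_I}\rangle_l\ll h^{-5/4},\qquad m(l,\rho)\ll h^{3/2}\rho^2\quad(h^{-3}\le\rho\ll1).
\end{equation}

\begin{lemma}\label{scale}
Suppose that all lengths $l'\in[l,h^{100}l]$ are admissible, and take maxima over them. Then
\begin{enumerate}
\item[(a)] $m(l,\rho)\ll\rho^2(1+\max F(l',C\rho^2))$ for $h^{-2}\le\rho\ll\eta^{1/2}$;
\item[(b)] $m(l,1)\ll\max\rho_0^{-2}(1+m(l',\rho_0))$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{desc}
Suppose that all lengths in $[l,h^{200}l]$ are admissible, and that $\vk_l^{3/2}\le\delta\le h^{-1/5}$. Put
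$$\mathcal E=h^{1/2-1/300}+\beta\max_{l\le l''\le h^{200}l}m(l'',1),\qquad \delta'=\delta(l/l')^{1/4}.$$
With maxima over $h^{0.19}l\le l'\le h^3l$, we have
\begin{enumerate}
\item[(a)] $F(l,\delta)\lesssim\mathcal E+\max F(l',\delta')$;
\item[(b)] $F(l,\delta)\lesssim\mathcal E+\max F^*(l',\delta',h)$ if $\delta=\vk_l^{3/2}$;
\item[(c)] $F^*(l,\delta,\chi)\lesssim\mathcal E+\max F^*(l',\delta',h^{-1/20}\chi)$ if $\delta=\vk_l^{3/2}$ and $\chi\ge h^{-20}$;
\item[(d)] $F^*(l,\vk_l^{3/2},h^{-20})\lesssim\mathcal E$ if $l\ge h^2$.
\end{enumerate}
\end{lemma}

\subsection{Proof of Proposition \ref{main}}
Put $\bar m(\vk)=\max\{m(l,1):l\ge H,\ \vk_l\le\vk\}$. Suppose that $\vk_l\le h^{-C}$ for a large $C$.

Start from $F(l,h^{-1/5})$ and apply Lemma \ref{desc}(a) repeatedly. At scale $l'$ the precision is $h^{-1/5}(l/l')^{1/4}$, while $\vk_{l'}=\vk_l(l'/l)^{3/2}$. The precision falls below $\vk_{l'}^{3/2}$ at the latest when $l'/l\ge\vk_l^{-3/5}$, hence at a scale with $\vk_{l'}\le h^5\vk_l^{1/10}$.

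From then on, enlarge the precision to $\vk_{l'}^{3/2}$ before each step. Apply (b) once, (c) $420$ times, and then (d). The total number of steps is bounded in terms of $J$, so
$$F(l,h^{-1/5})\lesssim h^{1/2-1/300}+\beta\,\bar m(\vk_l^{1/20}).$$
The two parts of Lemma \ref{scale} now give, for $\vk_l,\vk\le h^{-C'}$,
\begin{align*}
\rho_0^{-2}(1+m(l,\rho_0))&\lesssim h^{1/2-1/300}+\beta\,\bar m(\vk_l^{1/30}),\\
\bar m(\vk)&\lesssim h^{1/2-1/300}+\beta\,\bar m(\vk^{1/40}).
\end{align*}
Iterate the second inequality $j$ times, where $j$ is an absolute constant with $\beta^j\le h^{-2}$, and finish with \eqref{triv}. We obtain an absolute $C''$ such that
$$\rho_0^{-2}(1+m(l,\rho_0))\ll h^{1/2-1/400}\qquad\text{whenever }\vk_l\le h^{-C''}.$$

Take $l\asymp H/\rho_0^2$, so that $\rho_0w_l\asymp1$. Then $\vk_l\ll h^8/D$, which is small enough when $J$ is large. On each $I$, let $G_2$ be the sum over $\Omega_I$ and let $G_1$ be the rest. The bound for $G_1$ follows from \eqref{triv}. Lemma \ref{avg} with $w=1$ and $Y\asymp l$ gives $\E\|G_2\|_2^2\ll lH^2D^3(1+m(l,\rho_0))$, as required. \qed

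\subsection{Proof of Lemma \ref{avg}}
Rescale so that $l=w=1$. Let $G_j$ be the sum over the chords whose velocity is nearest to $j\in\mathbb Z^2$. Each $\varphi_\om$ is the $z$-divergence of a field bounded in $C_c^\infty$, so $G_j=\operatorname{div}_zF_j$.

Applying $\nabla_z$ and $\partial_x+j\cdot\nabla_z$ to $F_j$ produces sums of bounded functions supported on unit tubes. Hence
$$\sum_j\int(1+|t+j\cdot\zeta|^2)(1+|\zeta|^{-2})\,|\hat G_j(t,\zeta)|^2\,dt\,d\zeta$$
is bounded by a constant times the number of pairs in the statement. Now use Cauchy--Schwarz and $\sum_j(1+|t+j\cdot\zeta|^2)^{-1}\ll Y(1+|\zeta|^{-1})$. \qed

\subsection{Proof of Lemma \ref{three}}\label{good}
Let $I^*$ have length $l^*$, with $\vk_{l^*}\le1$ and $\rho_*v_{l^*}\ll1$. In its frame, tile the $(A,B)$-space by cubes of side $\rho_*$. Only $O(H^2D^2\rho_*^{-4})$ of them can contain chords.

The {\it body} of the cube with centre $(A,B)$ is the set of $(\xi,b,s)$ whose value and velocity at $0$, in this frame, are within $C\rho_*$ of $A\cdot(\xi,1)$ and $B\cdot(\xi,1)$. Its volume times $\nu$ is $\asymp n_*=h^{3/2}\rho_*^2$. Cut each of its three sides into $h^3$ equal parts. Call the cube, and the chords in it, {\it good} if each of the resulting boxes $U$ has $P(U)\le2C\nu|U|$.

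By \eqref{unif}, the expected number of bad chords in a cube is $O(h^{18}n_*)$. So bad chords have average $O(h^{-20})$. A good cube and its neighbours contain $O(n_*\cdot n_*h^{-3})=O(\rho_*^4)$ chords.

Discard $(\om,I)$ if $\om$ is bad for some such ancestor $I^*$ of $I$. Discard it also if some third particle with $\|d_{\om,q}\|_I\ll1$ has $\xi_q$ within $h^{-100}$ of $\xi$ or $\xi'$. In the frame of $I$, the body of a unit cube contains two particles with $\xi$-coordinates this close with probability $O(h^{-97})$. The cube itself contains $O(\rho_*^4)$ chords that are good at the scale $\rho_*^2l$. So the discarded pairs have average $O(h^{-17})$, and they contribute $O(h^{-12})$.

For the remaining pairs, $n(\om,I)$ is at most the average over $x\in I$ of the number of $q$ with $\xi_q\in\Xi_\om$, $|d_{\om,q}(x)|\le\rho w_l$ and $|d'_{\om,q}(x)|\ll\rho v_l$.

Suppose that $|d'_{\om,q}(x)|\asymp\rho_*v_{l^*}$ with $\vk_{l^*}\le1$. On $I^*\ni x$, the particle $q$ lies in the body of the cube of $\om$. So there are $O(\jmath n_*)$ such particles, and each is counted for a time $O(\rho w_l/(\rho_*v_{l^*}))$. Their average contribution over $I^*$ is $O(h^{3/2}\jmath\rho\cdot\rho_*v_{l^*}/v_l)$. The sum over $\rho_*v_{l^*}\ll\rho v_l$ is $O(h^{3/2}\jmath\rho^2)$.

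Slower particles lie in the body for the length $l^*\asymp l\vk_l^{-2/3}$, at which $\vk_{l^*}\asymp1$. Since $|d''_{\om,q}|\ge\kappa h^{-200}$, each of them is counted for a time $O(h^{100}l\vk_l^{-1/2})$. They contribute $O(n_*h^{100}\vk_l^{1/6})=O(h^{-20})$. \qed

\subsection{Proof of Lemma \ref{scale}}
(a) Sort the pairs by the dyadic size $a\ll\rho$ of $|B_g|$. Those with $a\le\rho h^{-2}$ contribute at most $m(h^2l,C\rho/h)\ll\rho^2$, by \eqref{triv}.

For the others, take the ancestor $I'$ of length $l'=cl/a^2$, with $c$ small. In its frame the pair satisfies \eqref{edge} with $\delta\ll\rho a$. It is counted for a proportion $O(\rho a)$ of the intervals $I\subset I'$. Summing over $a$ proves (a).

(b) Put $l_i=4^il/\rho_0^2$ for $0\le i\le i_0$, where $2^{i_0}=\rho_*^2$. On each interval of length $l_{i_0}$, sort the chords by initial velocity into squares of side $cv_l$. Let $\varphi_i\ge0$ be the dilate of a fixed bump to width $2^iw_l=\rho_0w_{l_i}$, with integral one.

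For each class let $\Phi_i=\sum\varphi_i(z-\g_\om(x))$. The sum runs over the chords of the class that lie in $\Omega_{I_i}$, where $I_i\ni x$ has length $l_i$. Let $\Phi_i'$ be the same sum with $\varphi_{i+1}$. Then $0\le\Phi_i'\le\Phi_{i+1}$, so
$$\|\Phi_0\|\le\sum_{i<i_0}\|\Phi_i-\Phi_i'\|+\|\Phi_{i_0}\|,\qquad\text{where }\ \|\Phi\|^2=\frac{w_l^2}{H^2D^3}\,\E\sum_{\rm classes}\|\Phi\|_2^2 .$$
We have $m(l,1)\ll\|\Phi_0\|^2$. Lemma \ref{avg} with $Y=2^i\rho_0^{-2}$ gives
$$\|\Phi_i-\Phi_i'\|^2\ll2^{-i}\rho_0^{-2}(1+m(l_i,\rho_0)).$$
In $\Phi_{i_0}$, a chord that is good at the scale $\rho_*^2l$ overlaps $O(\rho_*^4)$ chords of its class at any time. Any other chord overlaps $O(h^4\rho_*^4)$ of them, by \eqref{iso}, and such chords have average $O(h^{-20})$. Hence $\|\Phi_{i_0}\|\ll1$. \qed

\subsection{Proof of Lemma \ref{desc}(a)--(c)}
Write $\vk=\vk_l$ and $\delta_1=\delta+\vk$. Note that $\delta_1^2\ll\delta$. The following lemma is proved in the appendix.

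\begin{lemma}\label{clus}
Take $n$ curves $A+Bx+\vk Cx^2$ with bounded $A,B,C\in\R^2$, and a graph on them satisfying \eqref{edge}. Let $n_\eta$ count the ordered pairs whose points $(A,B)$ lie in a common cube of the $\eta$-grid. Then all but $O(\beta n^2+\eta^{-3/2}n_\eta)$ edges lie inside disjoint clusters, each of one of two kinds.

In a {\rm bush}, there is $x_0\in[-1,2]$ such that all differences satisfy $g(x_0)\la\delta$.

In a {\rm sheet}, there is a unit vector $e$ such that all differences satisfy
\begin{equation}\label{sheet}
e\cdot A_g,\ e\cdot B_g\la\delta_1,\qquad e\cdot C_g\la\chi|B_g|+\delta/\vk,
\end{equation}
and $g(x)\la\delta$ at every $x\in[-\eta^{-2},\eta^{-2}]$ with $e^\perp\cdot g(x)=0$.
\end{lemma}

Each edge lies in a cube of one of boundedly many tilings of the $(A,B)$-space by cubes of bounded side. Fix a tiling and apply the lemma in each cube, after subtracting the centre of the cube. By Lemma \ref{scale}(a), the uncovered edges contribute $O(\mathcal E)$. So do the clusters with at most $h^{0.45}$ members. In a spread graph, so do the bushes.

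It remains to bound the normalized sum of $\mu^2$ over the other clusters, whose sizes satisfy $h^{0.45}\le\mu\ll h^3$. Choose a dyadic $M$, with $M\asymp h^{0.1}$ in case (a) and $M^2\asymp\mu h^{-1/4}$ in cases (b) and (c). We treat each value of $M$ separately.

The points $(A,B)$ of a cluster lie within $\la\delta_1$ of a $2$-plane, so they meet $O(M^2)$ cubes of side $1/M$. We can therefore cover half of the cluster by disjoint groups of size $\asymp\mu/M^2$, each inside one such cube. The groups contain $\asymp\mu^2/M^2$ pairs of distinct curves, which we call {\it close}.

Close pairs with $|B_g|<\eta/M$ are counted by $m(l'',C\eta^{1/2}/M)$, where $l''\asymp l/\eta$. After multiplication by $M^2$ they contribute $O(\mathcal E)$, by Lemma \ref{scale}(a).

Sort the other close pairs by $|B_g|\asymp a$, where $\eta/M\le a\ll1/M$. Each of them has $g(x)\la\delta$ at some $x\ll1/\eta$. For a bush this is the definition. For a sheet, $|e^\perp\cdot B_g|\gg a$, so $e^\perp\cdot g$ has a zero in that range.

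Pass to the ancestor $I'$ of length $l'=cl/a^2$. In its frame these pairs satisfy \eqref{edge} with precision $\la\delta(l/l')^{1/2}$, which is less than $\delta'$. A given pair comes from $O(1/(aM))$ intervals $I\subset I'$. So the contribution of this $a$ is bounded by
$$M^2\cdot\frac1{aM}\cdot\frac l{l'}\ll aM\ll1$$
times the size of the new graph. This proves (a).

In cases (b) and (c), a chord has $O(h^{1/4})$ close partners from each $I$. An edge coming from $I$ can satisfy $|g(x)|\le h^{-4}$ in the new frame only at times within $O(l/\eta)$ of $I$. Hence the new graph is spread, which proves (b).

In case (c) only sheets remain. The wedge $B_g\wedge C_g$ does not depend on the origin of time. By \eqref{sheet}, its value in the new frame is
$$\ll|e\cdot C_g|+|e\cdot B_g|/a\la\chi/M+\vk^{1/2}+M\delta_1 .$$
This is less than $h^{-1/20}\chi$, which proves (c). \qed

\subsection{Proof of Lemma \ref{desc}(d)}
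As above, only sheets of size $\asymp\mu$ with $h^{0.45}\le\mu\ll h^3$ matter. In them
\begin{equation}\label{pencil}
e\cdot A_g,\ e\cdot B_g,\ e\cdot C_g\ll h^{-19}.
\end{equation}
Let $\mathsf f$ be the average of the indicator of membership in such a sheet, and put $\Lambda=h^{1/300}$. We suppose that $\mathsf f\mu\ge h^{1/2}/\Lambda$ and derive a contradiction.

\subsubsection{Rooms}
With $\bar\xi=(\xi+\xi')/2$ we have $e\cdot C_\om=2e_1\bar\xi-e_2\bar\xi^2+O(h^{-2})$. So on a sheet, $\bar\xi$ is confined to at most two intervals of length $O(1/h)$.

Give a particle the coordinates $(t,\mathbf v)\in\R\times\R^2$, where $t=h\xi$ and $\mathbf v$ consists of its value and velocity at $0$ in the frame. A chord $(p,p')$ determines the line $\mathbf v=\ell_\om(t)$ through its particles, whose slope we denote by $[p,p']$. A {\it room} fixes the integer part $t_0$ of $t_p$, and the unit squares containing $\ell_\om(t_0)$ and $[p,p']$. After a shear, the particles and slopes of a room are bounded.

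Slopes within a sheet differ by $O(1/h)$. We may cut every sheet into $O(1)$ parts before fixing $\mu$. So we may assume that each sheet lies in one room, and that $t_p$ and $t_{p'}$ each vary by less than $1/(10C_0)$ on it.

From a sheet, form the $\asymp\mu^2$ pairs consisting of the first particle of one chord and the second particle of another. Since $v_l\le1/h$, these are chords for a larger $C_0$. Each arises from $O(1)$ rooms, and each has $\gg\mu$ third particles in the sense of Lemma \ref{three}, with $\jmath\asymp1/h$ and $\rho\asymp1$. So the normalized number of occupied rooms is $O(h^{1/2}\mu^{-3})$.

Put $r=C_1\mu^{-1/3}$ with $C_1$ large, and $\varsigma=\Lambda^{-10}$. Then $1/h\ll r\le\varsigma^3$. By Lemma \ref{three} and Markov's inequality, nine tenths of the chords in our sheets are {\it tame} in the following sense. Each particle of the chord has
\begin{itemize}
\item $O(\Lambda\mu)$ particles within any fixed bounded distance;
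\item $O(\Lambda\mu\varsigma^3)$ particles within distance $2\varsigma$;
\item $O(\Lambda)$ other particles within distance $r$, none of them with a $t$-coordinate within $\varsigma r$ of its own.
\end{itemize}
Comparing $\mathsf f$ with the number of rooms, we find a room containing $\gg\mu/\Lambda$ sheets that are at least half tame. Let $S$ be the set of particles of their tame chords. Then $|S|\ll\Lambda\mu$, and a cube of side $\varsigma$ contains $O(\Lambda\mu\varsigma^3)$ points of $S$.

\subsubsection{A relation between slopes}
Put $\pi_\om=(t-t_p)(t-t_{p'})$. Take two chords $\om=(p,p')$ and $\om_1=(q,q')$ of one sheet. By \eqref{pencil}, the function $\pi_\om-\pi_{\om_1}$ and both components of $\ell_{\om_1}-\ell_\om$ are multiples of $e^\perp\cdot(t/h,1)$, up to $O(h^{-17})$ on the room.

In particular, $(t_p,t_{p'})$ stays near a fixed algebraic curve. So the points $(p,p')\in\R^6$ of a sheet meet $O(r^{-3})$ cubes of side $r/2$. Each of our sheets therefore contains $\gg\mu$ pairs of distinct tame chords with $|p-q|\le r$ and $|p'-q'|\le r$.

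For such a pair, at $t=t_q$ we have $|\pi_\om-\pi_{\om_1}|\gg\varsigma r$ and $\ell_{\om_1}-\ell_\om\ll r$. Hence
$$\ell_{\om_1}-\ell_\om=\mathbf a\,(\pi_\om-\pi_{\om_1})+O(h^{-16})\qquad\text{with }\mathbf a\ll1/\varsigma .$$
Evaluating at $t_q$ and $t_{q'}$ gives, up to $O(h^{-14})$,
$$[p,q]=[p,p']+\mathbf a(t_q-t_{p'}),\qquad[p',q']=[p,p']+\mathbf a(t_{q'}-t_p).$$
Adding these, we obtain
\begin{equation}\label{slopes}
[p,q]+[p',q']=2[p,p']+O(r/\varsigma).
\end{equation}

\subsubsection{The count}
Join $(p,q)$ to $(p',q')$. This defines a bipartite graph with $O(\Lambda^2\mu)$ vertices and $\gg\mu^2/\Lambda$ edges. So it has $\gg\mu^3\Lambda^{-4}$ paths $(p,q)$, $(p',q')$, $(p_1,q_1)$. The particles $p,q,p'$ determine $q'$, by \eqref{iso} and the disjointness of the sheets.

There are $O(\Lambda^5\mu^3\varsigma)$ paths with $|t_p-t_{p_1}|\le\varsigma$. For the other paths, fix the two ends. By \eqref{slopes}, they determine $[p,p']-[p_1,p']$ up to $O(r/\varsigma)$. This expression is affine in $\mathbf v_{p'}$, with coefficient $(t_{p'}-t_p)^{-1}-(t_{p'}-t_{p_1})^{-1}$ of size $\gg\varsigma$. So $p'$ lies within $O(\varsigma)$ of a fixed algebraic curve, and there are $O(\Lambda\mu\varsigma^2)$ choices for it.

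Altogether $\Lambda^{-4}\ll\Lambda^5\varsigma=\Lambda^{-5}$, which is false for large $h$. \qed

\appendix
\section{Clusters}

We prove Lemma \ref{clus}. Write $X=(A,B)$, viewed as a $2\times2$ matrix, and $Q(X)=A\wedge B$.

\subsection{Preliminaries}
Delete the curves that lie in $\eta$-cubes with more than $\eta^{3/2}n$ members. This removes at most $\eta^{-3/2}n_\eta$ edges. Now any set lying within $O(\eta)$ of an algebraic curve of bounded degree has $O(\eta^{1/2}n)$ members. We call such a set {\it thin}, and we call a set with $\gg\eta^{1/4}n$ members {\it large}. We use two facts.

(R) Suppose that a large set lies within $\eta$ of a $2$-plane, and that a polynomial of bounded degree on the plane is $\la t$ on the projection of the set. Then its coefficients are $\la t$. Indeed, by Remez's inequality, the set where a polynomial of norm one is less than $\eta^C$ contains no $\eta$-square. So it lies within $O(\eta)$ of its boundary, and is thin.

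(S) Suppose that there are at least $\beta_1n^2$ edges, with $\beta_1\gg\beta^5$. For four random vertices, their common neighbourhood $W$ carries on average $\sum\deg^5/n^4\ge\beta_1^5n^2$ edges. We may exclude any event of probability $O(\eta^{1/2})$. So we can choose the four vertices in such a way that $W$ is large, and $\gg\beta_1^5n^2$ edges join $W$ to vertices that have a large set of neighbours in $W$.

\subsection{The linear approximation}\label{lin}
Take any set of at least $\beta n^2$ edges. Each edge has $Q(X-X')\ll\delta_1$. Apply (S), with $X_1,X_2,X_3$ not within $\eta$ of a line.

The two affine functions $Q(X-X_i)-Q(X-X_1)$, $i=2,3$, are $O(\delta_1)$ on $W$. So $W$ is within $\la\delta_1$ of a $2$-plane $\Pi$. By (R), the restriction of $Q(\cdot-X_1)$ to $\Pi$ has coefficients $\la\delta_1$. Since $Q$ is nondegenerate, we can move $\Pi$ by $\la\delta_1$ to make its direction totally isotropic.

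Then $Q(\cdot-X_0)$ is affine on $\Pi$, with gradient $\asymp\operatorname{dist}(X_0,\Pi)$. By (R), every vertex with a large set of neighbours in $W$ is within $\la\delta_1$ of $\Pi$. So $\gg\beta^5n^2$ edges have both ends near $\Pi$. The plane has one of the two forms
$$\{Xu={\rm const}\}\qquad\text{or}\qquad\{e\cdot A=c_0,\ e\cdot B=c_1\},$$
where $u$ and $e$ are unit vectors. We now improve the precision from $\delta_1$ to $\delta$.

\subsection{Points}
In the first case, discard the edges with $|X-X'|<\eta$. The crossing time $x$ of any other edge satisfies $u\wedge(1,x)\la\delta_1$. So all crossing times are within $\la\delta_1$ of one of them.

Replace each curve by its tangent line at that time. This changes its values at the crossing times by $\la\delta$. Now repeat Section \ref{lin} with $\vk=0$. Planes of different forms share only a thin set of curves, so the new plane is again of the first form. Evaluating at the crossing time of a surviving edge, we find a point $(x_0,z_0)$ such that $\gg\beta^{25}n^2$ edges have both ends satisfying $\g(x_0)-z_0\la\delta$.

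\subsection{Surfaces}
In the second case, attach to each curve near $\Pi$ the line $y=a+bx$, where $(a,b)=(e^\perp\cdot A,e^\perp\cdot B)$. Attach to it also the quadratic $n_\g(x)=e\cdot\g(x)-c_0-c_1x\la\delta_1$. Discard the edges with $|b-b'|<\eta$. For any other edge, $n_\g-n_{\g'}\la\delta+\delta_1^2\ll\delta$ at the abscissa where the two lines meet.

Apply (S) with four curves whose slopes $b_i$ are $\eta$-separated, and with no three of the points $(a_i,b_i)$ within $\eta$ of a line. Put $x_i=(a_i-a)/(b-b_i)$. For every curve of $W$,
$$\det\big(1,\ x_i,\ x_i^2,\ n_i(x_i)\big)_{i\le4}\la\delta .$$
After multiplication by $\prod(b-b_i)^2$, this is a polynomial in $(a,b)$. By (R) its coefficients are $\la\delta$. Evaluate it at a line through the intersection of lines $i$ and $j$, otherwise in general position. We find that $n_i-n_j\la\delta$ at that intersection.

Interpolate at the vertices and the midpoints of the triangle formed by the first three lines. This gives a polynomial $Z(x,y)\la\delta_1$ of degree at most two which agrees with $n_i$ on line $i$, for $i\le3$, up to $\la\delta$.

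Outside a thin set, each curve of $W$ then has $n_\g(x)-Z(x,a+bx)\la\delta$ at three separated points, and hence identically. The same follows for each curve with a large set of neighbours in $W$, because the neighbours meeting it over an interval of length $\eta$ form a thin set. Thus $\gg\beta^{25}n^2$ edges have both ends satisfying
\begin{equation}\label{surf}
G(x,\g(x))\la\delta\ \text{ coefficientwise},\qquad G(x,z)=e\cdot z-c_0-c_1x-Z(x,e^\perp\cdot z).
\end{equation}

Let $Z_2$ be the quadratic part of $Z$. The coefficient of $x^2$ in \eqref{surf} gives $\vk\,e\cdot C-Z_2(1,b)\la\delta$. On an edge, \eqref{edge} gives $e\cdot C_g\la\chi+\delta_1$. Apply (R) to the neighbours of one vertex. It shows that the nonconstant coefficients of $Z_2(1,b)$ are $\la\vk\chi+\delta$.

Hence any two curves satisfying \eqref{surf} satisfy \eqref{sheet}. Where $e^\perp\cdot g(x)=0$, the number $e\cdot g(x)$ is the difference of their values of $G$. So the curves satisfying \eqref{surf} form a sheet.

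\subsection{Disjointness}
Call the point or the surface just found a {\it model}. Remove the edges it covers and repeat. After $O(\beta^{-25})$ steps, fewer than $\beta n^2$ edges remain.

Link two models if at least $\eta^{1/4}n$ curves are close to both. Linked models are of the same kind, and they differ by $\la\delta$. For points, this follows from two common curves with $|X-X'|\ge\eta$. For surfaces, the linear parts agree up to $\la\delta_1$ after a choice of sign. Since $\delta_1^2\ll\delta$, the difference $G-G'$ is then a quadratic polynomial in $(x,e^\perp\cdot z)$, up to $\la\delta$. It is $\la\delta$ on a large set of lines, so its coefficients are $\la\delta$ by (R).

These distances add along chains, which have length $O(\beta^{-25})\la1$. So all the curves belonging to a connected component of models are within $\la\delta$ of a single model. Only $O(\beta^{-50}\eta^{1/4}n)=O(\beta n)$ curves belong to two components. Deleting them leaves disjoint clusters. \qed

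\begin{thebibliography}{GLPS}
\bibitem[CD]{CD} D. Chatzakos and P. Dimakis, Square root cancellation in the hyperbolic lattice counting problem over cocompact groups, arXiv:2609.33829.
\bibitem[ES]{ES} G. Elekes and E. Szab\'o, How to find groups? (and how to use them in Erd\H os geometry?), Combinatorica {\bf 32} (2012).
\bibitem[EGM]{EGM} J. Elstrodt, F. Grunewald and J. Mennicke, {\it Groups acting on hyperbolic space}, Springer, 1998.
\bibitem[Fa]{Fa} K. J. Falconer, On the Hausdorff dimensions of distance sets, Mathematika {\bf 32} (1985).
\bibitem[GLPS]{GLPS} F. Golse, P.-L. Lions, B. Perthame and R. Sentis, Regularity of the moments of the solution of a transport equation, J. Funct. Anal. {\bf 76} (1988).
\bibitem[Go]{Go} A. Good, Cusp forms and eigenfunctions of the Laplacian, Math. Ann. {\bf 255} (1981).
\bibitem[GK]{GK} L. Guth and N. H. Katz, On the Erd\H os distinct distances problem in the plane, Ann. of Math. {\bf 181} (2015).
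\bibitem[GSW]{GSW} L. Guth, N. Solomon and H. Wang, Incidence estimates for well spaced tubes, Geom. Funct. Anal. {\bf 29} (2019), arXiv:1904.05468.
\bibitem[IS]{IS} A. Iosevich and S. Senger, Sharpness of Falconer's $\frac{d+1}2$ estimate, Ann. Acad. Sci. Fenn. Math. {\bf 41} (2016).
\bibitem[LP]{LP} P. Lax and R. Phillips, The asymptotic distribution of lattice points in Euclidean and non-Euclidean spaces, J. Funct. Anal. {\bf 46} (1982).
\bibitem[Le]{Le} B. M. Levitan, Asymptotic formulae for the number of lattice points in Euclidean and Lobachevskii spaces, Russian Math. Surveys {\bf 42} (1987).
\bibitem[Re]{Re} A. Reznikov, Rankin--Selberg without unfolding and bounds for spherical Fourier coefficients of Maass forms, J. Amer. Math. Soc. {\bf 21} (2008), arXiv:math/0509077.
\bibitem[Za]{Za} J. Zahl, Breaking the $3/2$ barrier for unit distances in three dimensions, Int. Math. Res. Not. (2019).
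\end{thebibliography}
\end{document}
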